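\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{thmC}{Theorem C}
\theoremstyle{definition}
\newtheorem{defi}[theorem]{Definition}
\newtheorem{exa}[theorem]{Example}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\e}{\varepsilon}
\newcommand{\f}{\varphi}
\newcommand{\A}{\mathcal A}
\newcommand{\DD}{\mathcal D}
\newcommand{\ddb}{\partial\overline\partial}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\subjclass[2010]{32W20, 32Q15, 32J27, 53C55}
\keywords{Monge-Amp\`ere volumes, plurinegative metrics, balanced metrics}

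\begin{document}

\title[Plurinegative metrics and the $\ddb$-lemma]{Plurinegative metrics, balanced metrics and the $\ddb$-lemma}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ be a compact complex manifold carrying a hermitian metric $\omega$ with $dd^c\omega\le 0$. We prove that $X$ is K\"ahler as soon as it is balanced, or as soon as the metrics Aeppli-cohomologous to $\omega$ have bounded volume. It follows that every compact complex threefold carries a nonzero pluripositive current.

We then construct manifolds which satisfy the $\ddb$-lemma and contain Hopf manifolds. They show that the $\ddb$-lemma does not bound Monge-Amp\`ere volumes, and that it is not a bimeromorphic invariant in any dimension $n\ge 4$.
\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

On a compact hermitian manifold $(X,\omega)$ of dimension $n$, the mass of $(\omega+dd^c\f)^n$ depends on the $\omega$-plurisubharmonic potential $\f$; here $dd^c=i\ddb$. Much of hermitian pluripotential theory requires the supremum $v_+(\omega)$ of these masses to be finite, or their infimum $v_-(\omega)$ to be positive \cite{GL22}. This is a genuine restriction: Xia-Zhang \cite{XZ26} have found that $v_+=+\infty$ on the Hopf threefold.

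Angella-Guedj-Lu \cite{AGL} related these bounds to the sign of $dd^c\omega$. In dimension $3$, a \emph{pluripositive} metric ($dd^c\omega\ge0$) yields $v_+<+\infty$ and a \emph{plurinegative} one ($dd^c\omega\le0$) yields $v_->0$. They also discussed how such metrics interact with the two other classical substitutes for the K\"ahler condition: the existence of a \emph{balanced} metric ($d\omega^{n-1}=0$), and the $\ddb$-lemma. These two conditions are the subject of this article.

\smallskip

Pluripositive metrics often coexist with balanced ones, for instance on complex parallelizable manifolds and on many twistor spaces \cite{AGL}. Our main result is that for the other sign this happens only on K\"ahler manifolds. For a smooth $(1,0)$-form $\alpha$ we put $D\alpha=i(\partial\bar\alpha-\bar\partial\alpha)$, and we consider
$$
\A(\omega)=\{\omega+D\alpha\;:\;\omega+D\alpha>0\},\qquad v_A(\omega)=\sup_{g\in\A(\omega)}\int_Xg^n\;\ge\;v_+(\omega).
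$$
The inequality $dd^c\omega\le0$ is understood in the weakest sense, namely on each complex $2$-plane.

\begin{thmA}
Let $X$ be a compact complex manifold and let $\omega$ be a hermitian metric such that $dd^c\omega\le0$. The following are equivalent:
\begin{enumerate}
\item $X$ admits a K\"ahler metric;
\item $X$ admits a balanced metric;
\item $v_A(\omega)<+\infty$.
\end{enumerate}
\end{thmA}

The sign cannot be reversed, as the Iwasawa manifold shows. The plurinegative class is much larger than the pluriclosed one: it contains all Vaisman manifolds \cite{AGL}, and it is the natural setting of Ivashkovich's extension theory \cite{Iv04}.

In the limiting case $dd^c\omega=0$, the implication $(2)\Rightarrow(1)$ is the conjecture of Fino-Vezzoni \cite{FV15}. It has been checked on the Fujiki class by Chiose \cite{Chi14}, on twistor spaces by Verbitsky \cite{Verb14}, on quotients of homogeneous spaces with compact isotropy by Kwong \cite{Kwo26}, and in the presence of a hermitian connection with parallel torsion by Chen-Zheng \cite{CZ26}, where further references can be found.

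Allowing the inequality has a consequence for \emph{all} threefolds, about which the pluriclosed case says nothing. A threefold need not have any smooth plurisigned metric \cite{Chi14,AGL}, but it always has a degenerate one.

\begin{thmB}
Every compact complex threefold carries a nonzero positive $(1,1)$-current $\tau$ such that $dd^c\tau\ge0$.
\end{thmB}

We then turn to the $\ddb$-lemma. It is noted in \cite{AGL} that it does not force $v_-=v_+$, and it is proved there that the finiteness of $v_+$ passes to submanifolds. Whether the $\ddb$-lemma itself passes to submanifolds is equivalent to the question of its bimeromorphic invariance \cite{Ale17,ASTT20,Ste21}, which has a positive answer in dimension $3$ \cite{RYY19}.

\begin{thmC}\leavevmode
\begin{enumerate}
\item There is a compact threefold which satisfies the $\ddb$-lemma and contains a smooth non-K\"ahler compact surface.
\item For every $n\ge4$, the $\ddb$-lemma is not a bimeromorphic invariant of compact complex $n$-folds.
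\item There is a compact fivefold which satisfies the $\ddb$-lemma and on which $v_+=+\infty$.
\end{enumerate}
\end{thmC}

The proof of Theorem A starts from the observation that a maximizer of the volume in $\A(\omega)$ is balanced, hence K\"ahler. This idea was put forward by Dinew-Popovici \cite{DiP20} for hermitian-symplectic threefolds, and it is used in \cite{Kwo26,CZ26}, where symmetry makes the problem finite dimensional. No regularity theory is available for maximizers in general, so we work with smooth almost minimizers of a convex entropy.

In Section \ref{sec:flow} we build a damped version of the pluriclosed flow of Streets-Tian \cite{ST10}, which exists for all time on plurinegative metrics. In Section \ref{sec:entropy} it selects almost minimizers with small torsion, in the spirit of the flow interchange method of \cite{MMS09}. In Section \ref{sec:volumes} we deduce that $v_A(\omega)$ is finite. In Section \ref{sec:current} we adapt the reference volume form to the metric, so that small torsion implies closedness in the limit. This produces a K\"ahler current, and we conclude by \cite{DP04,Chi14}. Theorem C is proved independently in Section \ref{sec:examples}.

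\section{Preliminaries}

All manifolds are connected. Up to Section \ref{sec:current}, $X$ is a compact complex manifold of dimension $n\ge2$, $\omega$ is a plurinegative metric and $\A=\A(\omega)$. We identify a metric with its fundamental form.

\subsection{Notation}

We fix a Gauduchon metric $\gamma$ with $\int_X\gamma^n=1$ \cite{Gau77}, and rescale $\omega$ so that $\omega\ge\gamma$. Functions are integrated against $\gamma^n$, and $|B|$ is the measure of a set $B$. For a metric $g$ we write
$$
\det g=g^n/\gamma^n,\qquad \tr g=\tr_\gamma g,\qquad V=\tr_g\gamma,\qquad \Delta=g^{k\bar l}\partial_k\partial_{\bar l}.
$$
Diagonalizing $g$ gives $g\ge\gamma/V$, $V\tr g\ge1$, $(\det g)^{1/n}\le\tr g$, and
\begin{equation}\label{eq:elem}
1+\tr g\le 2(1+V)^n\det g.
\end{equation}
We fix a smooth $\chi:\R\to[0,1]$, equal to $1$ on $(-\infty,1]$ and to $0$ on $[2,+\infty)$.

If $f\in L^\infty$ has mean zero, there is a unique $w$ of mean zero with $\Delta_\gamma w=f$. The standard bounds on the Green function give
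\begin{equation}\label{eq:green}
\|w\|_{C^1}\le C\|f\|_{L^\infty},\qquad \|dw\|_{L^1}\le C\|f\|_{L^1},\qquad \sup w\le C\sup(-f).
\end{equation}

\subsection{Torsion identities}

Let $g\in\A$, with Chern connection $\nabla$. Its torsion and its Lee form are
$$
H_{ij\bar l}=\partial_ig_{j\bar l}-\partial_jg_{i\bar l},\qquad \theta_i=g^{j\bar l}H_{ij\bar l}.
$$
Norms are taken with respect to $g$ unless otherwise indicated; thus $|\theta|^2\le n|H|^2$. Since $\partial g^{n-1}=\theta\wedge g^{n-1}$, real functions $f,y$ satisfy
\begin{equation}\label{eq:ibp}
\int_Xf\,\Delta y\;g^n=-\re\int_X\langle\partial f+f\theta,\partial y\rangle\,g^n.
\end{equation}

Put $\Gamma_{ik\bar l}=\partial_ig_{k\bar l}$. At a point where $g_{i\bar j}=\delta_{ij}$, and summing over repeated indices, we define three hermitian forms
\begin{gather*}
S_{i\bar j}=-g_{i\bar j,k\bar k}+\Gamma_{ki\bar l}\overline{\Gamma_{kj\bar l}},\qquad Q_{i\bar j}=H_{ik\bar l}\overline{H_{jk\bar l}},\\
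N_{i\bar j}=g_{i\bar k,k\bar j}+g_{k\bar j,i\bar k}-g_{k\bar k,i\bar j}-g_{i\bar j,k\bar k}.
\end{gather*}
Here $S$ is the second Chern-Ricci curvature, and $Q\ge0$ has trace $|H|^2$. The number $-N(\xi,\bar\xi)$ is the sum of the values of $dd^cg=dd^c\omega$ on the bivectors $\xi\wedge\partial_k$. Therefore
$$
N\ge0,\qquad |N|\le CV^2.
$$

\begin{lem}\label{lem:id}
Let $w\in C^\infty(X)$, $\f=\log\det g-w$ and $a=a(g)=\frac12\partial\f-\theta$. Set $\rho=dd^c(w+\log\det(\gamma_{i\bar j}))$. Then
\begin{gather}
Da=-S+Q+N-\rho,\qquad \tr_gDa=\Delta\f+|H|^2+\tr_gN,\label{eq:Da}\\
(\partial a)_{ij}=g^{k\bar l}\nabla_kH_{ij\bar l}.\label{eq:da}
\end{gather}
\end{lem}

\begin{proof}
We have $(Da)_{i\bar j}=\f_{i\bar j}-\partial_{\bar j}\theta_i-\partial_i\overline{\theta_j}$. At a point where $g_{i\bar j}=\delta_{ij}$,
$$
\f_{i\bar j}=g_{k\bar k,i\bar j}-\Gamma_{ik\bar l}\overline{\Gamma_{jk\bar l}}-\rho_{i\bar j},\qquad
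\partial_{\bar j}\theta_i=g_{k\bar k,i\bar j}-g_{i\bar k,k\bar j}-H_{ik\bar l}\overline{\Gamma_{jk\bar l}}.
$$
Completing the square with $\Gamma_{ik\bar l}-H_{ik\bar l}=\Gamma_{ki\bar l}$ gives the first formula, and the second one is its trace. Next, $\partial_iH_{jk\bar l}+\partial_jH_{ki\bar l}+\partial_kH_{ij\bar l}=0$ yields
$$
(\partial a)_{ij}=\partial_j\theta_i-\partial_i\theta_j=\partial_kH_{ij\bar k}+\Gamma_{il\bar k}H_{jk\bar l}-\Gamma_{jl\bar k}H_{ik\bar l}.
$$
Substitute $\Gamma_{il\bar k}=\Gamma_{li\bar k}+H_{il\bar k}$, and likewise for $j$. The two terms quadratic in $H$ cancel, and \eqref{eq:da} remains.
\end{proof}

The next inequality is a pointwise form of Streets' estimate for the generalized metric \cite{Str16}; see also \cite{JS20,GJS23}. In those works $dd^cg=0$, and it comes from a holomorphic structure on $T\oplus T^*$. There is no such structure here, but a condition at one point is enough.

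\begin{lem}\label{lem:U}
Let $\xi$ be a holomorphic vector field and $\kappa$ a smooth $(1,0)$-form near $x$. Assume that the functions $\partial_{\bar l}\kappa_j-\xi^iH_{ij\bar l}$ and their derivatives $\partial_k$ vanish at $x$. Let $\dot U$ be the variation of $U=|\xi|^2+|\kappa|^2$ induced by $\dot g=-S+Q$ and $\dot\kappa=\iota_\xi\partial a$. Then $U\dot U\le U\Delta U-|\partial U|^2$ at $x$.
\end{lem}

\begin{proof}
We compute at $x$ in a unitary frame, and put $P_{ik}=H_{ij\bar k}\overline{\kappa_j}$. Evaluating hermitian forms on $\kappa$ through $g$, we have $Q(\kappa)=|P|^2$ and $Q(\xi)=|\bar\partial\kappa|^2$. The Bochner formula and \eqref{eq:da} give
\begin{align*}
\Delta|\xi|^2&=|\nabla_k\xi^i|^2-S(\xi),\\
\Delta|\kappa|^2&=|\nabla_k\kappa_j|^2+Q(\xi)+S(\kappa)+2\re\big(\nabla_k\xi^i\,P_{ik}+\langle\dot\kappa,\kappa\rangle\big).
\end{align*}
Since $\dot U=\dot g(\xi)-\dot g(\kappa)+2\re\langle\dot\kappa,\kappa\rangle$, we obtain
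$$
\Delta U-\dot U=|\n abla_k\xi^i+\overline{P_{ik}}|^2+|\nabla_k\kappa_j|^2.
$$
On the other hand $\partial_kU=(\nabla_k\xi^i+\overline{P_{ik}})\overline{\xi^i}+\nabla_k\kappa_j\,\overline{\kappa_j}$. The claim follows from the Cauchy-Schwarz inequality.
\end{proof}

\section{A damped flow}\label{sec:flow}

When $dd^c\omega=0$, the equation $\partial_t\alpha=a(\omega+D\alpha)$ is the reduced form of a twisted pluriclosed flow \cite{ST10,Str16}. We add two lower order terms to it.

\begin{theorem}\label{thm:flow}
Given $w\in C^\infty(X)$, there is $\lambda_0>0$ with the following property. Let $\lambda\ge\lambda_0$, let $\beta$ be a smooth $(1,0)$-form, and let $\eta$ be a smooth function with compact support on the bundle of positive definite $(1,1)$-forms. Then for any initial metric in $\A$, the equation
\begin{equation}\label{eq:flow}
\partial_t\alpha=a(g)-\lambda\big(\alpha-\eta(g)\beta\big),\qquad g=\omega+D\alpha>0,
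\end{equation}
has a smooth solution on $X\times[0,+\infty)$.
\end{theorem}

\begin{proof}
\emph{Step 1: short time existence.} The principal part of $a_j$ is $\Delta\alpha_j-i\partial_j\im(g^{k\bar l}\partial_{\bar l}\alpha_k)$. To start from a time $t_0$, we add to the right-hand side the form
$$
i\partial\im\big(g^{k\bar l}\partial_{\bar l}(\alpha-\alpha(t_0))_k\big),
$$
which lies in the kernel of $D$. The new quasilinear system has symbol $\Delta$ at time $t_0$, so it can be solved for a short time. With $g(t)$ known, \eqref{eq:flow} is a linear ODE for $\alpha$, whose solution satisfies $\omega+D\alpha=g$. It remains to bound $g$ on a finite interval $[0,t_1)$.

\smallskip

\emph{Step 2: lower bound.} Let $\hat\nabla$ and $\hat H$ be the Chern connection and the torsion of $\omega$, and let $\mathbf 1_\eta$ be the indicator of $\{g\in{\rm supp}\,\eta\}$. By \eqref{eq:Da},
\begin{equation}\label{eq:gflow}
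\partial_tg=-S+Q+N-\rho+\lambda(\omega-g)+\lambda D(\eta\beta).
\end{equation}
The Chern-Lu formula for $W=\tr_g\omega$ reads $\Delta W\ge\langle S,\omega\rangle+|\nabla-\hat\nabla|^2-CW^2$. Since $Q+N\ge0$ and $|\omega|^2\ge W^2/n$, we get
$$
(\partial_t-\Delta)W\le(C_0-\lambda/n)W^2+\lambda W+\mathbf 1_\eta\big(C-c|\hat\nabla g|^2\big),
$$
where $c>0$ and $C_0$ only depends on $\omega$ and $\rho$. For $\lambda\ge\lambda_0:=n(C_0+1)$, the maximum principle bounds $W$. Moreover
\begin{equation}\label{eq:W}
(\partial_t-\Delta)W\le C-c\,\mathbf 1_\eta|\hat\nabla g|^2.
\end{equation}

\emph{Step 3: upper bound.} The $(2,0)$-form $\sigma=\partial\alpha$ satisfies
\begin{equation}\label{eq:sigma}
\partial_{\bar l}\sigma_{ij}=H_{ij\bar l}-\hat H_{ij\bar l},\qquad \partial_t\sigma=\partial a-\lambda\sigma+\lambda\partial(\eta\beta).
\end{equation}
The formula $U(\xi,\zeta)=|\xi|^2+|\zeta+\iota_\xi\sigma|^2$ defines a hermitian form of determinant $1$ on $T\oplus T^*$. Consider the maximum of $\log U+W-C_1t$ over $\omega$-unit vectors $(\xi,\zeta)$ and over a compact time interval. Assume it is attained above $x\in X$ at a positive time; there $U\ge1$.

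In coordinates centered at $x$, extend $\xi$ as a constant and $\zeta$ as $\zeta_j+\bar z^l\xi^i\hat H_{ij\bar l}(z)$. Then Lemma \ref{lem:U} applies to $\kappa=\zeta+\iota_\xi\sigma$, and $\log(|\xi|_\omega^2+|\zeta|_\omega^2)$ is bounded in $C^2$ near $x$. By Step 2, the terms of \eqref{eq:gflow} other than $-S+Q$ have norm at most $C(1+\mathbf 1_\eta|\hat\nabla g|)$, and so does $\lambda\partial(\eta\beta)$. The term $-\lambda\sigma$ contributes $-2\lambda\re\langle\kappa-\zeta,\kappa\rangle\le\lambda|\zeta|^2\le C$ to $\partial_tU$. Using \eqref{eq:W}, we find at the maximum point
$$
0\le C+\mathbf 1_\eta\big(C|\hat\nabla g|-c|\hat\nabla g|^2\big)-C_1.
$$
This is absurd for $C_1$ large. Hence $U$ is bounded on $[0,t_1)$, and so are $g$ and $\sigma$.

\smallskip

\emph{Step 4: gradient bound.} By \eqref{eq:da}, \eqref{eq:gflow} and \eqref{eq:sigma}, each local component $f$ of $(g,\sigma)$ solves an equation $(\partial_t-\Delta)f=B(z,g,\sigma,\hat\nabla g)$, where $B$ is smooth and is a polynomial of degree at most $2$ in $\hat\nabla g$. By the Krylov-Safonov, $L^p$ and Schauder estimates \cite{Lie96}, a bound on $|\hat\nabla g|+|\hat\nabla\sigma|$ gives interior bounds on all derivatives.

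Assume this quantity is unbounded, and rescale parabolically at points where it reaches its running maximum. We obtain in the limit a smooth \emph{nonconstant} pair $(g,\sigma)$ on $\C^n\times(-\infty,0]$, with $g,g^{-1},\sigma$ bounded, such that
$$
\partial_tg=-S+Q,\qquad\partial_t\sigma=\partial a,\qquad\partial_{\bar l}\sigma_{ij}=H_{ij\bar l}.
$$
By Lemma \ref{lem:U}, $(\partial_t-\Delta)U(v)\le0$ for every constant vector $v=(\xi,\zeta)$. Thus $\sup U(v)-U(v)$ is a supersolution with infimum $0$. By the weak Harnack inequality \cite{Lie96}, it tends to $0$ in normalized measure on $B_R\times(-2R^2,-R^2)$ as $R\to+\infty$. We can thus find a sequence of points along which $U(v)\to\sup U(v)$ for all $v$ in a countable dense set. Along it, $U$ converges to a form $U_\infty$ of determinant $1$, and $U\le U_\infty$ everywhere. As $\det U=1$, this forces $U\equiv U_\infty$. So $(g,\sigma)$ is constant, a contradiction.
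\end{proof}

\section{A convex entropy}\label{sec:entropy}

From now on, and until Section \ref{sec:proofs}, we assume that
\begin{equation}\label{eq:H}
\sup_{g\in\A}\int_X\tr g<+\infty.\tag{H}
\end{equation}

\subsection{Definition}

We fix a continuous function $w$, a smooth function $u_0\ge1$, and constants $0<\e\le\frac12$ and $K\ge1$. For $g\in\A$ and $M\in\R$ we set
$$
u=u_0+\tr g,\qquad \f=\log\det g-w+M,\qquad p=\f+\log(1+\f)-\e\log u.
$$

\begin{defi}
The pair $(g,M)$ is \emph{admissible} if $\f>0$ and $p>0$ on $X$. Its \emph{entropy} is then
$$
F(g,M)=M+\int_XE,\qquad E=Ke^{w-M-n\f}p^{-n}=Ke^{-(n+1)\f}p^{-n}\det g.
$$
\end{defi}

We also put $\nu=1+(1+\f)^{-1}\in[1,2]$ and
$$
m=-\frac{\partial E}{\partial M}=\Big(n+1+\frac{n\nu}p\Big)E,\qquad q=\frac E{pu}.
$$
Thus $E\le m$ and $qu\le m$, while $m\le(3n+1)E$ on $\{p\ge1\}$. We have $p\le2\f$, $\e\log u\le2\f$ and $\f\le p+\e\log u$. The last inequality and \eqref{eq:elem} give
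\begin{equation}\label{eq:Vlarge}
u^{1/2}\le2(\sup u_0)\,e^{p+w-M}(1+V)^n.
\end{equation}

At each point, $\log\det g-\e\log u$ is concave in $g$, since its Hessian in a direction $h$ is $-|h|^2+\e(\tr h/u)^2$. Hence $p$ is concave in $(g,M)$, admissible pairs form a convex set, and $\log E$ is strictly convex. So is $E$.

Since $\f>0$ we have $e^{(w-M)/n}\le\tr g$, so \eqref{eq:H} bounds $M$ from below. Thus $\inf F$ is finite, and $M$ stays in a compact interval $[M_-,M_+]$ when $F\le\inf F+1$.

Assume that $w$ is smooth and fix $g$. The admissible values of $M$ form a half-line. At its endpoint $p$ is a smooth nonnegative function with a zero, so $\int_Xp^{-n}=+\infty$. Therefore $F(g,\cdot)$ has a unique minimum point $M(g)$. It depends smoothly on $g$ and is characterized by
\begin{equation}\label{eq:mass}
\int_Xm=1.
\end{equation}

\subsection{Almost minimizers with small torsion}

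For smooth $w$, we define the \emph{dissipation} of an admissible pair by
$$
\DD=\int_X\Big(|H|^2+|\partial\f|^2+\frac{|\partial p|^2}{p^2}+\frac{|\partial\f|^2}{p(1+\f)^2}\Big)E.
$$
The point of the following estimate is that its constants do not depend on $w$.

\begin{theorem}\label{thm:key}
There is $A\ge1$, depending only on $\gamma$ and $u_0$, with the following property. For all smooth $w$, all $\e,K$ and all $\delta>0$, there is $g\in\A$ such that the pair $(g,M(g))$ satisfies $F\le\inf F+\delta$ and
\begin{equation}\label{eq:key}
\frac{\DD}{16\e}+A\int_XVm+n\int_Xq\,\Delta_\gamma w\le9nA.
\end{equation}
\end{theorem}

\begin{proof}
Let $E'[h]$ denote the derivative of $E$ when $g$ moves in the direction $h$. Explicitly,
$$
-E'[h]=n\Big(\big(1+\frac\nu p\big)\tr_gh-\frac{\e\tr h}{pu}\Big)E.
$$
We have $\tr\omega\le u\tr_g\omega$, $\tr_g\omega\ge V$ and $m/2\le n(1+\nu/p)E\le m$. Hence
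\begin{equation}\label{eq:source}
|E'[h]|\le C|h|\,m,\qquad -E'[\omega-g]\ge(V/4-n)\,m.
\end{equation}

\emph{Step 1: the direction $Da$.} The function $u$ is the squared norm of the holomorphic section $(1,{\rm id})$ of $\mathcal O\oplus{\rm Hom}((T,\gamma),(T,g))$, where $\mathcal O$ has the metric $u_0$. Hence $\Delta\log u\ge-\tr S/u-CV$. Put $Z=\tr_g(Q+N)\ge|H|^2$. By \eqref{eq:Da}, the derivatives in the direction $Da$ satisfy
$$
\dot\f=\Delta\f+Z,\qquad \frac{\dot u}u\le\Delta\log u+Z+A_0V-\frac{\Delta_\gamma w}u,
$$
with $A_0=A_0(\gamma,u_0)\ge1$. For $y=\f+\log p$ we infer, since $\nu\ge\e$, that
$$
\dot y\ge\Delta y+|H|^2+\frac{|\partial p|^2}{p^2}+\frac{|\partial\f|^2}{p(1+\f)^2}-\frac{\e A_0V}p+\frac{\e\Delta_\gamma w}{pu}.
$$
As $E\gamma^n=Ke^{-ny-\f}g^n$, formula \eqref{eq:ibp} yields
\begin{align*}
\int_XE\,\Delta y&=\int_X\Big((n+1)|\partial y|^2-\re\Big\langle\frac{\partial p}p+\theta,\partial y\Big\rangle\Big)E\\
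&\ge\int_X\Big(|\partial y|^2-\frac{|\partial p|^2}{2p^2}-\frac{|H|^2}2\Big)E.
\end{align*}
Now $E'[Da]=-n\dot yE$ and $|\partial\f|^2\le2|\partial y|^2+2|\partial p|^2/p^2$, so that
\begin{equation}\label{eq:diss}
\int_XE'[Da]\le-\frac\DD8+\e A_0\int_XVm-n\e\int_Xq\,\Delta_\gamma w.
\end{equation}

\emph{Step 2: choice of the flow.} Fix $\lambda\ge\max(\lambda_0,8A_0)$ and set $r=16A_0\e/\lambda\le1$. We may assume that $\delta\le1$ and $(1+\lambda)\delta\le\e$. Choose $g_0=\omega+D\alpha_0\in\A$ such that $F(g_0,M_0)\le\inf F+\delta$, where $M_0=M(g_0)$, and let $\beta=(1-r)\alpha_0$.

Let $L$ be large and $\psi=\log\det g-w+M_+$. In the bundle of positive forms, the inequalities $\e\log u\le2\psi$ and $\log(1+\psi)\le2L$ define a compact set. We can therefore choose $\eta$ with compact support such that
$$
\eta=\chi\big(L^{-1}\log(1+\psi)\big)\quad\text{wherever }\e\log u\le2\psi.
$$
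Let $g_t$ solve \eqref{eq:flow} with initial value $g_0$. The smooth function $f(t)=F(g_t,M(g_t))$ is bounded below, so there is a first time $t\ge0$ at which $f'(t)\ge-\delta$. We take $g=g_t$ and $M=M(g)$.

Then $F(g,M)\le f(0)\le\inf F+\delta$, hence $\f\le\psi\le\f+M_+-M_-$. The above formula for $\eta$ thus holds on all of $X$, and $|\partial\eta|\le CL^{-1}|\partial\f|/(1+\f)$. We have $f'(t)=\int_XE'[\partial_tg]$ and
$$
\partial_tg=Da+\lambda r(\omega-g)+\lambda(1-r)h_1+\lambda h_2,
$$
where $h_1=(1-\eta)(\omega-g)+\eta(g_0-g)$ and $h_2=D(\eta\beta)-\eta D\beta$.

\smallskip

\emph{Step 3: the error terms.} In this step constants do not depend on $L$. Since $|\beta|^2\le CV$, it follows from \eqref{eq:source} that
\begin{equation}\label{eq:h2}
\int_XE'[h_2]\le\frac CL\Big(\DD+\int_XVm\Big).
\end{equation}
Let $E_0$ be the density of $(g_0,M_0)$. By convexity, $E'[g_0-g]\le E_0-E+(M_0-M)m$. We multiply by $\eta$ and integrate. Using \eqref{eq:mass}, \eqref{eq:source} and $F(g_0,M_0)-F(g,M)\le\delta$, we get
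$$
\int_XE'[h_1]\le\delta+\int_X(1-\eta)(C-V/4)\,m.
$$
On $\{\eta<1\}$ we have $\f\ge e^L-C$. At such a point, if $p\ge1$ then $m\le Ce^{-n\f}$ is uniformly small for large $L$. If $p\le1$ then $\e\log u\ge\f-1$, so $V\ge4C$ for large $L$ by \eqref{eq:Vlarge}. Hence
\begin{equation}\label{eq:h1}
\int_XE'[h_1]\le\delta+o(1)\quad\text{as }L\to+\infty.
\end{equation}
Adding up \eqref{eq:source}--\eqref{eq:h1}, we obtain for $L$ large
$$
\frac\DD{16}+2A_0\e\int_XVm+n\e\int_Xq\,\Delta_\gamma w\le16nA_0\e+(1+\lambda)\delta+\e.
$$
This gives \eqref{eq:key} with $A=2A_0$.
\end{proof}

\section{Uniform bounds on volumes}\label{sec:volumes}

\begin{theorem}\label{thm:vol}
Condition \eqref{eq:H} implies $v_A(\omega)<+\infty$.
\end{theorem}

\begin{proof}
For a smooth positive probability measure $\mu=e^w\gamma^n$, set
$$
I(\mu)=\inf_{g\in\A}\int_X(\mu/g^n)^n\,d\mu.
$$
We show that $I$ is a positive constant. This is enough, since the choice $\mu=g^n/\int_Xg^n$ then gives $\int_Xg^n\le I^{-1/n}$.

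\smallskip

\emph{Step 1.} We claim that there are $c>0$ and $g_j\in\A$ such that $g_j^n/\mu\to c$ in measure and $c^{-n}\le I(\mu)$.

Let $(g_j,M_j)$ be given by Theorem \ref{thm:key} with $u_0=1$, $K=j$ and $\e=\delta=1/j$. As $\int_Xq_j\le1$, we have $\DD_j\to0$ and $\int_XV_jm_j\le C$. Put $\psi_j=\log(g_j^n/\mu)=\f_j-M_j$. By \eqref{eq:H}, $e^{\psi_j/n}$ is bounded in $L^1$. The constants $M_j$ are bounded below, and they tend to $+\infty$ because $\int_XE_j\le1$ while $K\to+\infty$. We write
$$
E_j\gamma^n=k_je^{-n\psi_j}(M_j/p_j)^n\mu,\qquad k_j=je^{-(n+1)M_j}M_j^{-n}.
$$

By \eqref{eq:Vlarge}, $V_j\to+\infty$ uniformly on $\{p_j\le1\}$. The mass of $m_j$ on this set thus tends to $0$, and $\liminf\int_XE_j>0$ by \eqref{eq:mass}. For fixed $g\in\A$, the pair $(g,M_j)$ is admissible when $j$ is large, so almost minimality gives
\begin{equation}\label{eq:compare}
\int_XE_j\le k_j\Big(\int_X(\mu/g^n)^n\,d\mu+o(1)\Big)+\frac1j.
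\end{equation}
In particular $\liminf k_j>0$.

For fixed $L$, we have $p_j\le(1+o(1))M_j$ on $\{\psi_j\le L\}$. Hence $e^{-n\psi_j}$ is bounded in $L^1$, and
$$
\int_{\{|\psi_j|\le L\}}|d\psi_j|_\gamma\le C_L\,\DD_j^{1/2}\Big(\int_X\tr g_j\Big)^{1/2}\longrightarrow0.
$$
By the Poincar\'e inequality applied to truncations, a subsequence of $\psi_j$ converges in measure to a finite constant $\log c$. Dividing \eqref{eq:compare} by $k_j$ and using Fatou's lemma, we get $c^{-n}\le I(\mu)$.

\smallskip

\emph{Step 2.} Let $\mu'$ be another smooth positive probability measure. The volume form of $(1-t)g_j+t\omega\in\A$ is at least $\max((1-t)^ng_j^n,t^n\omega^n)$. We let $j\to+\infty$, using bounded convergence, and then $t\to0$. This yields
$$
I(\mu')\le c^{-n}\int_X(\mu'/\mu)^{n+1}d\mu\le I(\mu)\int_X(\mu'/\mu)^{n+1}d\mu.
$$
Both measures have mass $1$, so the last integral is $1+O(\|\mu'/\mu-1\|^2_\infty)$. Along a segment $(\mu_t)$ we therefore have $|\log I(\mu_t)-\log I(\mu_s)|\le C|t-s|^2$. Thus $I$ is constant.
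\end{proof}

\section{Construction of a K\"ahler current}\label{sec:current}

The smallness of $\DD$ does not make $dg$ small in $L^1$, because $E$ may be too small where $g$ is large. The remedy is to choose $w$ so that $q$ is bounded below on most of $X$. In this section $K=1$ and $\int_Xu_0\le2$.

\subsection{Choosing the volume form}

We fix $u_0$ and $\e$, and write $F_w$ for $F$.

\begin{lem}\label{lem:q}
To each $w\in C^0(X)$ one can attach a measurable function $q_w$, with $0<q_w<+\infty$ almost everywhere, such that the following hold.
\begin{enumerate}
\item If $w_j\to w$ uniformly and $F_{w_j}(g_j,M_j)-\inf F_{w_j}\to0$, then $q_j\to q_w$ in measure. In particular $w\mapsto q_w$ is continuous for convergence in measure.
\item If moreover the $w_j$ are smooth, the $\Delta_\gamma w_j$ are uniformly bounded and the pairs $(g_j,M_j)$ come from Theorem \ref{thm:key}, then $q_j\to q_w$ in $L^1$.
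\end{enumerate}
\end{lem}

\begin{proof}
(1) Along a minimizing sequence of $F_w$, the constant $M$ is bounded, $\det g\ge e^{w-M}$, and $\tr g$ and $E$ are bounded in $L^1$. So, off sets of arbitrarily small measure, $(g,M)$ takes values in a compact part of the region $\{g>0,\f>0,p>0\}$. There $E$ is uniformly convex. Applying $F_w\ge\inf F_w$ to midpoints, we see that all minimizing sequences converge in measure to the same limit. This defines $q_w$.

The density $E$ is a decreasing function of $M-w$. Hence $\inf F_w$ is $1$-Lipschitz in $w$, and the sequence $(g_j,M_j+\|w_j-w\|_\infty)$ is minimizing for $F_w$. The assertion follows.

(2) We check that the $q_j$ are uniformly integrable. By \eqref{eq:mass}, $\int_{\{u\ge L\}}q\le1/L$. On $\{u\le L,\,p\ge1\}$ the function $q$ is bounded. On $\{u\le2L,\,p\le2\}$, the metric $g$ is uniformly equivalent to $\gamma$ and $E$ is comparable to $p^{-n}$. Since $\DD$ is bounded and $\e\,\partial\log u=\nu\partial\f-\partial p$, the function $\chi(u/L)\chi(p)p^{-n/2}$ is bounded in $W^{1,2}\subset L^{2n/(n-1)}$. Thus $1/p$ is bounded in $L^{n^2/(n-1)}$ on $\{u\le L,\,p\le1\}$. There $q\le Cp^{-n-1}$, and $n+1<n^2/(n-1)$.
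\end{proof}

\begin{prop}\label{prop:weight}
There are constants $s_0>0$, depending only on $(X,\omega,\gamma)$, and $C$, depending also on $u_0$, with the following property. For all $\e$ and all $R\ge2$, there exist a smooth $w$ and an admissible pair $(g,M)$ such that
$$
\DD\le C\e,\qquad\int_XVm\le10n,\qquad\int_X|dw|_\gamma\le C,\qquad|\{q\le s_0\}|\le C/R.
$$
\end{prop}

\begin{proof}
\emph{Step 1: a fixed point.} Let $R'\ge2$, to be chosen later. Pick a bounded, continuous, strictly increasing function $b$ on $(0,+\infty)$ with $b(1)=0$ and
$$
-2R\le b\le-R\text{ on }(0,\tfrac13],\qquad|b|\le1\text{ on }[\tfrac12,2],\qquad b\ge R'\text{ on }[3,+\infty).
$$
For $w\in C^0(X)$ there is a unique $s>0$ with $\int_Xb(q_w/s)=0$, and it depends continuously on $w$. By \eqref{eq:green}, the map $w\mapsto\Delta_\gamma^{-1}b(q_w/s)$ is continuous on $C^0(X)$ and has relatively compact image. Schauder's theorem provides $w$ of mean zero such that
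$$
\Delta_\gamma w=b(q_w/s).
$$
Choose smooth functions $w_j\to w$ of mean zero, with $\Delta_\gamma w_j\ge-3R$ and $\Delta_\gamma w_j\to\Delta_\gamma w$ boundedly almost everywhere. Let $(g_j,M_j)$ be given by Theorem \ref{thm:key} with $\delta=1/j$. By Lemma \ref{lem:q},
$$
\int_Xq_j\,\Delta_\gamma w_j\longrightarrow\int_X(q_w-s)\,b(q_w/s),
$$
and the last integrand is nonnegative. Hence \eqref{eq:key} gives $\DD_j\le C\e$ and $\int_XV_jm_j\le10n$ for large $j$. It also shows that the limit is at most $9A$, so that
\begin{equation}\label{eq:three}
\int_X(q_w-3s)_+\le\frac{9A}{R'},\quad|\{q_w\le\tfrac s3\}|\le\frac{14A}{sR},\quad\int_X|\Delta_\gamma w|\le1+\frac{18A}s.
\end{equation}

\emph{Step 2: a lower bound for $s$.} We drop the index $j$. If $p\ge p_1\ge1$ then $m\le(3n+1)e^{-p_1}\det g$. By Theorem \ref{thm:vol} we can fix $p_1$, depending only on $n$ and $v_A(\omega)$, such that $\int_{\{p\ge p_1\}}m\le1/4$.

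As $e^{w-M}\le\det g$, the mean of $w-M$ is at most $\log v_A(\omega)$. So $w-M\le CR$ by \eqref{eq:green}. Using \eqref{eq:Vlarge} and $\int_XVm\le10n$, we find $L$, independent of $R'$, such that $\int_{\{p\le p_1,u\ge L\}}m\le1/4$.

On the remaining set $m\le C_1qu$, with $C_1=(n+1)p_1+2n$. By \eqref{eq:mass},
$$
\frac1{2C_1}\le\int_{\{u\le L\}}qu\le3s\int_Xu+L\int_X(q-3s)_+.
$$
We now choose $R'=40ALC_1$. By \eqref{eq:three}, the last term is at most $1/(4C_1)$ for large $j$. Since \eqref{eq:H} bounds $\int_Xu$ independently of $u_0$, we conclude that $s\ge4s_0$ for some $s_0>0$ depending only on $(X,\omega,\gamma)$. The last two estimates of the statement now follow, for large $j$, from \eqref{eq:three} and \eqref{eq:green}.
\end{proof}

\subsection{Almost closed forms}

As in Chiose's approach to K\"ahler currents \cite{Chi16}, the test form is built into the data, here through $u_0$.

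\begin{prop}\label{prop:current}
There are $c_0,C_0>0$ with the following property. For every smooth semipositive $(n-1,n-1)$-form $\Omega$ with $\int_X\gamma\wedge\Omega=1$, there is a closed positive $(1,1)$-current $T$ such that
$$
\int_XT\wedge\gamma^{n-1}\le C_0\quad\text{and}\quad\int_XT\wedge\Omega\ge c_0.
$$
\end{prop}

\begin{proof}
Write $\gamma\wedge\Omega=v\gamma^n$ and take $u_0=1+v$. Fix $\delta_0>0$ such that $\int_Bv\le1/2$ whenever $|B|\le2\delta_0$. Let $(w,g,M)$ be given by Proposition \ref{prop:weight}, with $R$ so large that $G=\{q>s_0\}$ has measure at least $1-\delta_0$.

\smallskip

\emph{Step 1: a cutoff.} The functions $\det g$, $u$, $qu$ and $qV$ are bounded in $L^1$, uniformly in $\e$ and $R$. They are therefore uniformly bounded on a set $Y\subset G$ with $|Y|\ge1-2\delta_0$. On $Y$ the function $V$ is bounded as well, so $\det g$ and
$$
(pe^\f)^{n+1}=\frac{\det g}{qu}
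$$
lie between two positive constants. Since $p\le2\f\le2p+2\log u$, the same is true of $p$ and $\f$. Hence there is $L\ge1$, independent of $\e$ and $R$, such that $\f$, $-\log p$ and $M-w$ are at most $L$ on $Y$. For $L'\ge L$ we set
$$
\zeta=\chi\Big(\frac\f L\Big)\,\chi\Big(\frac{-\log p}L\Big)\,\chi\Big(\frac{M-w}{L'}\Big).
$$
The smooth form $\zeta g$ is semipositive, and its mass is bounded by \eqref{eq:H}. On $Y$ we have $\zeta=1$ and $v\le u\le m/s_0$. Since $g\ge\gamma/V$,
$$
\int_X\zeta g\wedge\Omega\ge\int_Y\frac vV\ge\frac{(\int_Yv)^2}{\int_YvV}\ge\frac{s_0}{40n}=:c_0.
$$

\emph{Step 2: closedness.} Let $\lambda_1\ge\dots\ge\lambda_n$ be the eigenvalues of $g$ with respect to $\gamma$. The $\gamma$-norm of a $(2,1)$-form is at most $\lambda_1\lambda_2^{1/2}$ times its $g$-norm. Therefore
$$
|d(\zeta g)|_\gamma\le CJ\lambda_1\lambda_2^{1/2}+\frac{Cu}{L'}|dw|_\gamma,\qquad J=|H|+|\partial\f|+\frac{|\partial p|}p,
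$$
and $\int_XJ^2E\le3\DD\le C\e$.

On the support of $\zeta$ we have $\f\le2L$, $e^{-2L}\le p\le4L$, $u\le e^{4L/\e}$ and $w-M\ge-2L'$. Thus $E\ge c(L,L')>0$ there. On the part lying in $G$ we have the better bound $E=pqu\ge e^{-2L}s_0\lambda_1$, so that
$$
\lambda_1^2\lambda_2/E\le C_L\lambda_1\lambda_2\le C_L\det(g+\omega).
$$
The integral of $\det(g+\omega)$ is at most $2^nv_A(\omega)$, which is finite by Theorem \ref{thm:vol}. Applying the Cauchy-Schwarz inequality on $G$ and on $X\setminus G$, we obtain
$$
\int_X|d(\zeta g)|_\gamma\le C_L\,\e^{1/2}+\frac{C(L,L',\e)}{R^{1/2}}+\frac{Ce^{4L/\e}}{L'}.
$$
We choose $\e$ small, then $L'$ large, then $R$ large. This gives a sequence of forms $\zeta g$ whose differentials tend to $0$ in $L^1$. Any weak limit $T$ is as required.
\end{proof}

\subsection{Proofs of Theorems A and B}\label{sec:proofs}

\begin{proof}[Proof of Theorem A]
We may assume $n\ge2$. Clearly (1) implies (2). If $\gamma_0$ is balanced then $\int_Xg\wedge\gamma_0^{n-1}$ is constant on $\A$, so (2) implies \eqref{eq:H}. Since $\tr g\le\det(g+\omega)$, condition (3) implies \eqref{eq:H}, and the converse is Theorem \ref{thm:vol}. It remains to deduce (1) from \eqref{eq:H}.

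The closed positive $(1,1)$-currents of mass at most $C_0$ form a compact convex set. If it were disjoint from the closed convex set $\{T\ge c_0\gamma\}$, the Hahn-Banach theorem would separate them by a smooth form $\Omega$. This form would be semipositive and nonzero, and after normalization it would contradict Proposition \ref{prop:current}. Hence $X$ carries a K\"ahler current.

By \cite[Theorem 3.4]{DP04}, there is then a modification $\pi:X'\to X$ such that $X'$ has a K\"ahler form $\omega'$. The top form $\pi^*dd^c\omega\wedge\omega'^{\,n-2}$ is nonpositive and exact, hence zero, so $dd^c\omega=0$. Finally, a manifold in the Fujiki class which has a pluriclosed metric is K\"ahler \cite[Theorem 2.2]{Chi14}.
\end{proof}

\begin{proof}[Proof of Theorem B]
Assume there is no such current. The image under $dd^c$ of the positive $(1,1)$-currents of mass $1$ is then a compact convex set, disjoint from the cone of positive $(2,2)$-currents. The Hahn-Banach theorem gives a smooth $(1,1)$-form $\omega\ge0$ with $\int_X\tau\wedge dd^c\omega<0$ for all nonzero $\tau\ge0$. In other words $-dd^c\omega$ is strictly positive. Adding a small hermitian form, we can assume $\omega>0$.

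The closed strictly positive $(2,2)$-form $-dd^c\omega$ is the square of a balanced metric \cite{Mic82}. By Theorem A, $X$ has a K\"ahler form $\omega'$. Then $\int_Xdd^c\omega\wedge\omega'<0$, which contradicts Stokes theorem.
\end{proof}

\section{Examples satisfying the $\ddb$-lemma}\label{sec:examples}

We use a finite quotient to remove the cohomology which obstructs the $\ddb$-lemma, a device employed by Sferruzza-Tomassini \cite{SfT22} for another purpose. We need three known facts.
\begin{itemize}
\item[(a)] If $H^{p,q}_{\bar\partial}(X)=0$ for all $p\ne q$, then $X$ satisfies the $\ddb$-lemma. Indeed the Fr\"olicher spectral sequence degenerates and induces pure Hodge structures \cite[(5.21)]{DGMS75}.
\item[(b)] Let $\tilde Y$ be the blow-up of $Y$ along a submanifold $Z$ of codimension $r\ge2$. Then $H^{p,q}_{\bar\partial}(\tilde Y)\simeq H^{p,q}_{\bar\partial}(Y)\oplus\bigoplus_{j=1}^{r-1}H^{p-j,q-j}_{\bar\partial}(Z)$, and $\tilde Y$ satisfies the $\ddb$-lemma if and only if both $Y$ and $Z$ do \cite{RYY19,ASTT20,Ste21}.
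\item[(c)] Pull-back by a generically finite surjection of compact manifolds is injective on Dolbeault cohomology, as one sees by pushing forward.
\end{itemize}

\subsection{An elliptic bundle and its quotient}

For $k\ge1$, let $Y_k$ be the quotient of
$$
\{[z:w]\in\PP^{2k+1}\;:\;z,w\in\C^{k+1}\setminus\{0\}\}
$$
by the group generated by $[z:w]\mapsto[e^{-1}z:w]$. It is a principal elliptic bundle over $\PP^k\times\PP^k$. The preimage of $\PP^{j-1}\times\{x\}$ is the Hopf manifold $\mathcal H_j=(\C^j\setminus\{0\})/\langle e^{-1}\rangle$.

Let $h_1=dd^c\log|z|^2$, $h_2=dd^c\log|w|^2$ and $\vartheta=\partial\log(|z|^2/|w|^2)$. The form $\vartheta$ is a connection form of the bundle, with $\partial\vartheta=0$ and $\bar\partial\vartheta=i(h_1-h_2)$.

The involution $\iota[z:w]=[w:z]$ acts on $Y_k$. It exchanges $h_1$ and $h_2$, and sends $\vartheta$ to $-\vartheta$. Its fixed locus consists of the four disjoint copies of $\PP^k$ given by $w=\pm z$ and $w=\pm e^{1/2}z$. Let $\tilde Y_k$ be the blow-up of this locus. The lift of $\iota$ fixes exactly the exceptional divisor, so
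$$
X_k=\tilde Y_k/\iota
$$
is a compact complex manifold of dimension $2k+1$.

\begin{prop}\label{prop:ddb}
The manifold $X_k$ satisfies the $\ddb$-lemma.
\end{prop}

\begin{proof}
Let $\mathcal R=\C[h_1,h_2]/(h_1^{k+1},h_2^{k+1})$. By the Borel spectral sequence, the Dolbeault cohomology of $Y_k$ is that of the subcomplex $\mathcal R\otimes\Lambda(\vartheta,\bar\vartheta)$, see \cite{Tan94}. Let $\mathcal K$ and $\mathcal C$ be the kernel and the cokernel of multiplication by $h_1-h_2$ on $\mathcal R$. We get, equivariantly,
$$
H_{\bar\partial}^{\bullet,\bullet}(Y_k)=\mathcal C\oplus\mathcal C\bar\vartheta\oplus\mathcal K\vartheta\oplus\mathcal K\,\vartheta\wedge\bar\vartheta.
$$
The involution is trivial on $\mathcal C=\C[h]/(h^{k+1})$. The space $\mathcal K$ also has dimension $k+1$, and it has the basis
$$
\sum_{i+j=d,\;i,j\le k}h_1^ih_2^j,\qquad k\le d\le2k.
$$
So $\iota$ is trivial on $\mathcal K$ too. The invariant cohomology is thus $\mathcal C\oplus\mathcal K\,\vartheta\wedge\bar\vartheta$, which lies in bidegrees $(p,p)$.

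Let $p\ne q$. By (b) and (c), pull-back identifies $H^{p,q}_{\bar\partial}(Y_k)$ with $H^{p,q}_{\bar\partial}(\tilde Y_k)$, so the latter has no nonzero invariant class. By (c), $H^{p,q}_{\bar\partial}(X_k)=0$. We conclude by (a).
\end{proof}

\subsection{Proof of Theorem C}

The Hopf manifold $\mathcal H_{k+1}$ lying over $\PP^k\times\{x\}$ differs from its image under $\iota$. Its strict transform in $\tilde Y_k$ is therefore mapped bimeromorphically onto a subvariety $Z_k\subset X_k$. By embedded resolution of singularities, a sequence of blow-ups $X_k'\to X_k$ with smooth centers turns $Z_k$ into a submanifold $Z_k'\subset X'_k$ bimeromorphic to $\mathcal H_{k+1}$.

(1) For $k=1$ the centers are points and curves. So the threefold $X_1'$ satisfies the $\ddb$-lemma, by Proposition \ref{prop:ddb} and (b). It contains the surface $Z_1'$, which has $b_1=1$.

(2) For $n\ge4$ the manifold $X_1'\times\PP^{n-3}$ satisfies the $\ddb$-lemma, by the K\"unneth formula. Its blow-up along $Z_1'\times\{{\rm pt}\}$ does not, by (b).

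(3) The finiteness of $v_+$ is a bimeromorphic invariant \cite{GL22} and passes to submanifolds \cite[Theorem A]{AGL}. If it held on $X_2$, it would hold on $X_2'$, on $Z_2'$ and on $\mathcal H_3$. This contradicts \cite[Theorem 1.1]{XZ26}.\qed

\begin{exa}
No resolution is needed in dimension $5$. If a line $\ell\subset\PP^2$ misses $x$, the Hopf surface over $\ell\times\{x\}$ is disjoint from its image under $\iota$, so it embeds in $X_2$. Blowing it up destroys the $\ddb$-lemma.
\end{exa}

\begin{exa}
The metric $h_1+h_2+i\vartheta\wedge\bar\vartheta$ on $Y_2$ is balanced, because $(h_1+h_2)^3\wedge(h_1-h_2)=0$. Since $Y_2$ contains $\mathcal H_3$, it has $v_+=+\infty$. Thus the sign of $dd^c\omega$ is also needed for the implication $(2)\Rightarrow(3)$ of Theorem A.
\end{exa}

\begin{thebibliography}{DGMS75}

\bibitem[Ale17]{Ale17} L.~Alessandrini, \emph{Proper modifications of generalized $p$-K\"ahler manifolds}, J. Geom. Anal. \textbf{27} (2017), 947--967.

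\bibitem[AGL]{AGL} D.~Angella, V.~Guedj, C.~H.~Lu, \emph{Plurisigned hermitian metrics}, arXiv:2207.04705.

\bibitem[ASTT20]{ASTT20} D.~Angella, T.~Suwa, N.~Tardini, A.~Tomassini, \emph{Note on Dolbeault cohomology and Hodge structures up to bimeromorphisms}, Complex Manifolds \textbf{7} (2020), 194--214.

\bibitem[CZ26]{CZ26} S.~Chen, F.~Zheng, \emph{Hermitian connections with parallel torsion and the Fino-Vezzoni conjecture}, arXiv:2609.27809.

\bibitem[Chi14]{Chi14} I.~Chiose, \emph{Obstructions to the existence of K\"ahler structures on compact complex manifolds}, Proc. Amer. Math. Soc. \textbf{142} (2014), 3561--3568.

\bibitem[Chi16]{Chi16} I.~Chiose, \emph{The K\"ahler rank of compact complex manifolds}, J. Geom. Anal. \textbf{26} (2016), 603--615.

\bibitem[DGMS75]{DGMS75} P.~Deligne, P.~Griffiths, J.~Morgan, D.~Sullivan, \emph{Real homotopy theory of K\"ahler manifolds}, Invent. Math. \textbf{29} (1975), 245--274.

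\bibitem[DP04]{DP04} J.-P.~Demailly, M.~P\u{a}un, \emph{Numerical characterization of the K\"ahler cone of a compact K\"ahler manifold}, Ann. of Math. \textbf{159} (2004), 1247--1274.

\bibitem[DiP20]{DiP20} S.~Dinew, D.~Popovici, \emph{A generalised volume invariant for Aeppli cohomology classes of Hermitian-symplectic metrics}, arXiv:2007.10647.

\bibitem[FV15]{FV15} A.~Fino, L.~Vezzoni, \emph{Special Hermitian metrics on compact solvmanifolds}, J. Geom. Phys. \textbf{91} (2015), 40--53.

\bibitem[GJS23]{GJS23} M.~Garcia-Fernandez, J.~Jordan, J.~Streets, \emph{Non-K\"ahler Calabi-Yau geometry and pluriclosed flow}, arXiv:2106.13716.

\bibitem[Gau77]{Gau77} P.~Gauduchon, \emph{Le th\'eor\`eme de l'excentricit\'e nulle}, C. R. Acad. Sci. Paris \textbf{285} (1977), 387--390.

\bibitem[GL22]{GL22} V.~Guedj, C.~H.~Lu, \emph{Quasi-plurisubharmonic envelopes 2: Bounds on Monge-Amp\`ere volumes}, arXiv:2106.04272.

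\bibitem[Iv04]{Iv04} S.~Ivashkovich, \emph{Extension properties of meromorphic mappings with values in non-K\"ahler complex manifolds}, Ann. of Math. \textbf{160} (2004), 795--837.

\bibitem[JS20]{JS20} J.~Jordan, J.~Streets, \emph{On a Calabi-type estimate for pluriclosed flow}, arXiv:1909.00808.

\bibitem[Kwo26]{Kwo26} J.~Kwong, \emph{The Fino-Vezzoni conjecture on homogeneous spaces}, arXiv:2608.08665.

\bibitem[Lie96]{Lie96} G.~M.~Lieberman, \emph{Second order parabolic differential equations}, World Scientific, 1996.

\bibitem[MMS09]{MMS09} D.~Matthes, R.~McCann, G.~Savar\'e, \emph{A family of nonlinear fourth order equations of gradient flow type}, Comm. Partial Differential Equations \textbf{34} (2009), 1352--1397.

\bibitem[Mic82]{Mic82} M.-L.~Michelsohn, \emph{On the existence of special metrics in complex geometry}, Acta Math. \textbf{149} (1982), 261--295.

\bibitem[RYY19]{RYY19} S.~Rao, S.~Yang, X.~Yang, \emph{Dolbeault cohomologies of blowing up complex manifolds}, J. Math. Pures Appl. \textbf{130} (2019), 68--92.

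\bibitem[SfT22]{SfT22} T.~Sferruzza, A.~Tomassini, \emph{Dolbeault and Bott-Chern formalities: deformations and $\ddb$-lemma}, J. Geom. Phys. \textbf{175} (2022).

\bibitem[Ste21]{Ste21} J.~Stelzig, \emph{The double complex of a blow-up}, Int. Math. Res. Not. (2021), 10731--10744.

\bibitem[Str16]{Str16} J.~Streets, \emph{Pluriclosed flow, Born-Infeld geometry, and rigidity results for generalized K\"ahler manifolds}, Comm. Partial Differential Equations \textbf{41} (2016), 318--374.

\bibitem[ST10]{ST10} J.~Streets, G.~Tian, \emph{A parabolic flow of pluriclosed metrics}, Int. Math. Res. Not. (2010), 3101--3133.

\bibitem[Tan94]{Tan94} D.~Tanr\'e, \emph{Mod\`ele de Dolbeault et fibr\'e holomorphe}, J. Pure Appl. Algebra \textbf{91} (1994), 333--345.

\bibitem[Verb14]{Verb14} M.~Verbitsky, \emph{Rational curves and special metrics on twistor spaces}, Geom. Topol. \textbf{18} (2014), 897--909.

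\bibitem[XZ26]{XZ26} M.~Xia, K.~Zhang, \emph{A counterexample to the bounded mass property}, arXiv:2608.21053.

\end{thebibliography}
\end{document}
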